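\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\llbracket #1\rrbracket}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
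\title{Hydrodynamic Limit for a Smooth Hamiltonian Chain without Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the heat equation from an autonomous $C^\infty$ Hamiltonian chain with finite range interaction, at fixed coupling. The chain is built for this purpose: each site is a clock with hyperbolic internal variables. In the diffusive scale, local equilibrium propagates and the energy profile converges in probability. The diffusivity is positive, finite, and given by the Green--Kubo formula. The proof adds a conservative noise along the stable directions, which has no macroscopic effect, and bounds a R\'enyi entropy relative to a corrected local equilibrium state.
\end{abstract}

\section*{Introduction}

The aim of this paper is to obtain the heat equation from Hamilton's equations alone. Consider a chain of $N$ interacting sites whose only conserved quantity is the energy. After space is rescaled by $N$ and time by $N^2$, the energy profile is expected to solve a diffusion equation, with a coefficient given by the Green--Kubo formula. Proving this for a deterministic system is a long-standing challenge \cite{BLR}.

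The usual remedy for the lack of ergodicity, which goes back to \cite{OVY,FFL}, is to add a conservative noise. In this way Simon \cite{Sim} obtained the diffusive limit of the harmonic chain with random velocity flips; see \cite{KOS} for recent work on the noisy harmonic chain. For anharmonic chains with noise, the Green--Kubo formula is studied in \cite{BO} and equilibrium fluctuations in \cite{OS}.

Much less is known without noise. Diffusion has been derived for independent particles \cite{BS}, and dissipative equations have been derived in low density limits \cite{BGS,DHM}. The integrable Toda lattice has been treated in the Euler scale \cite{AN}. Dolgopyat and Liverani \cite{DL} obtain a stochastic energy exchange from finitely many geodesic flows as the coupling vanishes. Bricmont and Kupiainen \cite{BK} prove diffusion for non-Hamiltonian coupled maps, with small total energy and an autonomous chaotic environment. The closest result is due to Canestrari, Liverani and Olla \cite{CLO}. They derive the heat equation for the mean energy of a harmonic chain in an external chaotic magnetic field, which varies on a time scale $N^{-\alpha}$ with $\alpha>6$. They also point out that, for interacting Hamiltonian systems at fixed density, both the hydrodynamic limit and the existence of the diffusivity are open.

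We prove both statements for an explicit chain (Theorems \ref{theo:hydro} and \ref{theo:gk}). Its Hamiltonian is smooth, autonomous, of finite range, and has no parameter depending on $N$. Only the initial condition is random. The model is designed to be tractable: the phase space of a site is not a cotangent bundle, and the energy is not a sum of kinetic and potential terms. We prove nothing about Fermi--Pasta--Ulam chains. The proof rests on four points.
\begin{itemize}
\item The dynamics \emph{hides a conservative noise}. Random displacements along the stable directions are forgotten exponentially fast, so they can be added without changing the macroscopic evolution. The idea of relating a hyperbolic flow to a Markov semigroup through its stable foliation is old \cite{MPC}. We choose the expansion rates so that the strong stable foliation is differentiable several times, as in \cite{HPS}.
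\item This noise is very degenerate, but its commutators with the unstable directions span the neutral ones. We turn this into a \emph{hypocoercive estimate}, uniform in $N$. The mechanism is Dolgopyat's non-integrability \cite{Dol}, and the modified Sobolev norm is in the style of Villani \cite{Vil}.
\item The system is not gradient. We solve a \emph{fluctuation-dissipation equation} approximately by Varadhan's method \cite{Var,KL}, and we correct the local equilibrium as in \cite{FUY,Sim}.
\item The hypocoercive estimate holds in $L^2$, so we replace the relative entropy of Yau's method \cite{Yau} by the \emph{R\'enyi entropy} of order two. Large energies are handled by killing the process when its profile is atypical.
\end{itemize}

\section{The Model and the Main Results}

\subsection{The Hamiltonian Chain}

Let $\sC_0\in SL_{10}(\Z)$ be the companion matrix of the polynomial $1-\lambda\prod_{r=1}^9(rK-\lambda)$, where $K$ is a large integer. Its eigenvalues are real, and equivalent to $1/(9!K^9),K,2K,\dots,9K$ as $K\to\infty$. We normalize its eigenvectors $u_0,\dots,u_9$ to have first coordinate $1$. Let $\sC=\sC_0^n$, with eigenvalues $\lambda_0<1<\lambda_1<\dots<\lambda_9$. We fix $K$ so large that, for every $n\ge1$,
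\begin{equation}\label{pinch}
\kappa:=-\log\lambda_0>7\log\lambda_9 .
\end{equation}
The matrix $\sC$ acts on each factor of $\theta=(\theta^1,\dots,\theta^{10})\in(\T^{10})^{10}$. The phase space of one site is the quotient of $(0,\infty)\times\R\times\T^{100}\times\T^{100}$ by
\[(p,q+1,\theta,\pi)\sim(p,q,\sC\theta,{}^t\sC^{-1}\pi),\]
with the symplectic form $dq\wedge dp+d\theta\wedge d\pi$. Under the Hamiltonian $p$, a site is a clock which applies $\sC$ to $\theta$ at each revolution. Unless stated otherwise, we use the representative with $q\in[0,1)$.

The chain consists of sites $x\in\T_N=\Z/N\Z$, with $N$ even. Fix $\chi\in C_c^\infty(0,1/5)$ with integral $1$. Let $h(a,b)=\cos2\pi a+\cos2\pi b+\cos2\pi(a+b)$, whose Hessian matrix is nowhere zero. For $0\le j\le4$, let $h_j(\theta)$ be $h$ evaluated at the first coordinates of $\theta^{2j+1}$ and $\theta^{2j+2}$. Put $m(p,p')=pp'/(p+p')$, and let $(c_j,k_j)_{1\le j\le4}$ be the four pairs with
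\[c_j(s)\in\{\cos2\pi s,\ \sin2\pi s\},\qquad k_j(p,p')\in\Big\{m^2,\ m^2\,\frac{p'-p}{p+p'}\Big\}.\]
The site energies $(e_x)$ are obtained from $(p_x)$ in three steps, with all the $q_x,\theta_x$ held fixed.
\begin{enumerate}
\item Multiply each $p_x$ by $1+\ve\chi(q_x)h_0(\theta_x)$.
\item For each even $x$, move the pair of coordinates $x,x+1$ for a time $\ve$ along the area preserving field $(\pd_2k,-\pd_1k)$, where $k=\chi(q_x)\sum_{j=1}^4h_j(\theta_x)\,c_j(q_x-q_{x+1})\,k_j$.
\item Do the same for each odd $x$.
\end{enumerate}
The Hamiltonian is
\begin{equation}
H_N=\sum_{x\in\T_N}e_x .
\end{equation}
Each $e_x=p_x(1+O(\ve))$ is a smooth function of the sites at distance at most $2$ from $x$. The chain is invariant under the even translations $\tau_x$.

Since $H_N$ does not depend on $\pi$, the variables $(p,q,\theta)$ evolve on their own, and we forget $\pi$. We use the coordinates $\omega=(e_x,q_x,\theta_x)_x$, where $(q_x,\theta_x)$ belongs to the mapping torus $\cN$ of $\sC$. We denote the flow by $\Phi_t$ and its generator by $\cA$. Steps 2 and 3 preserve volume, so the Liouville measure is a multiple of $\prod_xde_x\,\nu(dq_x,d\theta_x)$, where $\nu$ is the probability measure proportional to $dq\,d\theta/(1+\ve\chi h_0)$. The \emph{local equilibrium} associated with a positive profile $T(\cdot)$ on $\T$ is
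\begin{equation}
\mu^N_{T(\cdot)}=\prod_{x\in\T_N}\beta_xe^{-\beta_xe_x}\,de_x\,\nu(dq_x,d\theta_x),\qquad\beta_x=1/T(x/N).
\end{equation}
For constant $T$ this is the Gibbs measure, whose version on $\Z$ is denoted by $\mu_T$. We write $\mu$ for the Gibbs measure at $T=1$, on $\T_N$ or on $\Z$. The energy current is the local function $j_x$ given by Lemma \ref{lem:local} below, which satisfies $\cA e_x=j_{x-1}-j_x$.

\subsection{Hydrodynamic Equation}

\begin{theo}\label{theo:hydro}
There exist $n\ge1$ and $\ve_0>0$ such that, for every $0<\ve<\ve_0$, there is $D\in(0,\infty)$ with the following property. Let $T_0$ be a smooth positive function on $\T$, and let $T$ solve
\begin{equation}\label{heat}
\pd_tT=D\,\pd_y^2T,\qquad T(0,\cdot)=T_0 .
\end{equation}
Assume that the law of the initial condition $\omega$ has relative entropy $o(N)$ with respect to $\mu^N_{T_0(\cdot)}$. Let $G$ be continuous on $\T$, and let $u$ be a continuous local function with $|u|\le C(1+\sum_{|x|\le C}e_x)$. Then, for every $t\ge0$, in probability,
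\begin{equation}\label{lln}
\frac2N\sum_{x\ \mathrm{even}}G\Big(\frac xN\Big)(\tau_xu)(\Phi_{tN^2}\omega)\xrightarrow[N\to\infty]{}\int_\T G(y)\,\mu_{T(t,y)}(u)\,dy .
\end{equation}
In particular, $N^{-1}\sum_xG(x/N)\,e_x(\Phi_{tN^2}\omega)$ converges in probability to $\int_\T G(y)T(t,y)\,dy$.
\end{theo}

\begin{theo}\label{theo:gk}
For the same $n$ and $\ve$, and every constant temperature $T>0$,
\begin{equation}
D=\lim_{N,\tau\to\infty}\frac1{2N\tau T^2}\ \mu^N_T\bigg[\Big(\int_0^\tau\sum_{x\in\T_N}j_x\circ\Phi_s\,ds\Big)^2\bigg].
\end{equation}
\end{theo}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The coupling $\ve$ is fixed, and the profile $T_0$ need not be close to a constant.
\item The clocks are not an external drive. Their energy is the quantity which is transported, and their speeds depend on the state of their neighbors.
\item The flow is nonlinear, but it commutes with the scaling of all the $e_x$ by a common factor. This is why $D$ does not depend on the temperature.
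\end{enumerate}

\subsection{The Hidden Noise}

Let $\pd_{i,r}$ be the derivative in $\theta^i_x$ along $u_r$, and let $m_x=m(e_x,e_{x+1})$. We use the vector fields
\[\pd_{q_x},\qquad Y_x=m_x(\pd_{e_{x+1}}-\pd_{e_x}),\qquad S^0_{x,i}=\lambda_0^{-q_x}\pd_{i,0},\qquad U^0_{x,i,r}=\lambda_r^{-q_x}\pd_{i,r}\quad(r\ge1),\]
which are smooth and conserve $H_N$. We call them the \emph{frame} and denote them by $\nabla_\alpha$. Integrals, scalar products, norms and adjoints refer to a measure whose Liouville density is a function of $H_N$; the adjoints do not depend on this density. We put $\cD(F)=\int|\nabla F|^2$.

For an interval $\Lambda$, the symbols $\nabla_\Lambda$ and $\cD_\Lambda$ involve only the fields acting inside $\Lambda$. We write $\bar e_\Lambda$ for the mean energy in $\Lambda$, and $E_\Lambda$ for the conditional expectation given $\bar e_\Lambda$ and all the variables outside $\Lambda$. Then
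\begin{equation}\label{gap}
E_\Lambda(F-E_\Lambda F)^2\le C|\Lambda|^2E_\Lambda|\nabla_\Lambda F|^2 .
\end{equation}
Indeed, the process which redistributes uniformly the energy of each neighboring pair at rate one has a spectral gap at least $c|\Lambda|^{-2}$ \cite[Section 2]{GKS}. On a pair, $Y_x=-z(1-z)\pd_z$ with $z=e_x/(e_x+e_{x+1})$, and the Poincar\'e inequality of the logistic law bounds the variance in $z$ by $C\int(Y_xF)^2dz$. The compact connected factors $\cN$ are added by tensorization.

Let $\cC$ be the class of smooth local functions which are invariant under the scaling of the energies, and have bounded derivatives of all orders in $(\log e,q,\theta)$. The next two statements are proved in Appendix \ref{appa}.

\begin{lem}\label{lem:local}
We have $\cA=\sum_x\cA_x$, where $\cA_x=\pd_{p_x}H_N\,\pd_{q_x}-\pd_{q_x}H_N\,\pd_{p_x}$ in the original coordinates. The field $\cA_x$ is divergence free. It is a combination, with coefficients in $\cC$, of $\pd_{q_x}$ and of the $Y_y$ acting inside $\Lambda_x=[x-2,x+2]$.
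\end{lem}

The current $j_x$ is $m_x$ times the coefficient of $Y_x$ in $\cA$. The first moment $\sum xe_x$ is not defined on $\T_N$, so we add a real variable $P$, with $Y_xP=m_x$ and with the other frame fields acting trivially. This preserves the commutation relations of the frame, and $\cA P=\sum_xj_x$. In the expression $P-E_\Lambda P$, the variable $P$ stands for $\sum_{x\in\Lambda}xe_x$.

\begin{prop}\label{prop:stable}
Given $n$, for small $\ve$ there are fields $\bar S_{x,i}=S^0_{x,i}+\sum_\beta r_\beta\nabla_\beta$, where $\nabla_\beta$ runs over the $\pd_{q_y}$ and $Y_y$, such that
\begin{equation}\label{stable}
[\cA,\bar S_{x,i}]=\kappa\,(\cA q_x)\,\bar S_{x,i}.
\end{equation}
The coefficients $r_\beta$ are scale invariant. They are $O(\ve)$, with exponential decay away from $x$, together with their derivatives up to order six. They are obtained by periodization from coefficients on $\Z$ which are uniform limits of local functions.
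\end{prop}

Given a smooth positive periodic function $\sigma$, we put $S_{x,i}=\sigma(q_x)\bar S_{x,i}$. We write $SF$ for the family $(S_{x,i}F)$, and $S_xF$ for its part indexed by $x$. The \emph{noisy process} is the diffusion with generator $\cA-\sum S^*S$. Its densities evolve with the generator
\[\cL=-\cA-\sum S^*S .\]
The key estimate is the following, proved in Appendix \ref{appb}.

\begin{prop}\label{prop:hypo}
There is $n$ such that, for all small $\ve$, one can choose $\sigma$ and a family of fields $V$ with the following property. There is a fixed number of them per site, they are local combinations of the frame with coefficients in $\cC$, and
\begin{equation}\label{hypo}
\sum_V\langle VF,V\cL F\rangle\le-c\,\cD(F)+C\|SF\|^2,
\end{equation}
with $c,C>0$ independent of $N$. This holds for $F$ with three bounded frame derivatives on each energy shell, and for $P+F$.
\end{prop}

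From now on $n,\ve,\sigma$ are fixed. We put $|VF|^2=\sum_V(VF)^2$ and $Q(F)=\int|VF|^2$. For fixed $N$, the coefficients of $\cL$ have five bounded derivatives in $(\log e,q,\theta)$. By the differentiability of stochastic flows \cite{Kun}, all the solutions considered below therefore have the regularity required in \eqref{hypo}.

Since $E_{\Lambda_x}\cA_xF=0$, we have $-\langle\cL F,G\rangle=\cB_N(F,G)$, where
\begin{equation}\label{bilin}
\cB_N(F,G)=\sum_x\int\Big[S_xF\cdot S_xG+\cA_xF\,(G-E_{\Lambda_x}G)\Big].
\end{equation}
The second part is antisymmetric. By \eqref{gap}, $|\cB_N(F,G)|\le C\cD(F)^{1/2}\cD(G)^{1/2}$, and $F,G$ may involve $P$. We also record that
\begin{equation}\label{gradient}
\int(e_x+e_{x+1})Y_xG=\int(e_{x+1}-e_x)G .
\end{equation}
Finally, lift $q_x$ to $\R$. By \eqref{stable}, $e^{-\kappa q_x}\bar S_{x,i}$ commutes with the flow, and $\cA q_x\ge1/2$. Hence
\begin{equation}\label{decay}
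|S^l_{x,i}(G\circ\Phi_t)|\le Ce^{-\kappa t/2}\sum_{k=1}^l|\bar S^k_{x,i}G|\circ\Phi_t,\qquad l=1,2,\quad t\ge0 .
\end{equation}

Section \ref{sec:entropy} proves Theorem \ref{theo:hydro}, assuming the existence of a corrector. Section \ref{sec:corr} constructs this corrector and proves Theorem \ref{theo:gk}.

\section{Entropy Production}\label{sec:entropy}

\subsection{Introduction to the Method}

In this section $t$ is the microscopic time. Let $\psi_t$ be the Liouville density of the local equilibrium with profile $T(t/N^2,\cdot)$. We write $T_x,\beta_x$ for the values of $T$ and $1/T$ at $(t/N^2,x/N)$, and $\beta_x',\beta_x'',\dot\beta_x$ for macroscopic derivatives. We put $\gamma_x=N(\beta_{x+1}-\beta_x)$ and $\Theta=\frac12\log\psi_t$, so that $Y_x\Theta=-\gamma_xm_x/(2N)$. Integrals refer to the Liouville measure on $\{H_N\le2N\sup T_0\}$.

Let $\delta$ be the inverse of a large integer. Constants $c,C$ depend on the model and on bounds for $1/T$, $T$ and its derivatives, but not on $\delta$. Constants $C_\delta$ may depend on $\delta$. We always assume that $N$ is large given $\delta$, and $o(1)$ refers to $N\to\infty$.

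Cut $\T$ into arcs of length $\delta$. We call \emph{cells} the corresponding intervals $I$ of $\T_N$, and $T_I$ is the mean of $T_x$ over $I$. The good set is
\[\cG=\Big\{\sum_I(\bar e_I-T_I)^2\le1\Big\}.\]
On $\cG$, each cell carries an energy at most $C\delta N$.

We kill the process outside $\cG$. For each arc, choose smooth functions $0\le\phi_I^-\le\phi_I^+\le1$, respectively below and above its indicator, which differ only within distance $\delta^2$ of its ends. Put $a_I^\pm=(\delta N)^{-1}\sum_x\phi^\pm_I(x/N)(e_x-T_x)$. Let $k\in[0,1]$ be a smooth function of $\sum_{I,\pm}(a_I^\pm)^2$, equal to $0$ below $1/8$ and to $1$ above $1/4$. Since the energies are positive, $k=1$ outside $\cG$. Moreover $|\nabla k|^2\le C_\delta N^{-2}$.

Let $w=-\cA\Theta=(2N)^{-1}\sum_x\gamma_xj_x$, and let $c_0>0$ be a small constant to be chosen. Take a smooth $\vartheta_0$ with bounded derivatives, such that $\vartheta_0(s)=s$ for $s\le c_0$ and $\vartheta_0(s)\le\min(s,2c_0)$. The killing rate and the killed density are defined by
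\begin{equation}
\cK=\sqrt N\,k^2+w-\vartheta_0(w)\ge0,\qquad\pd_tf_t=\cL f_t-\cK f_t,\qquad f_0=\psi_0 .
\end{equation}
Our main goal is the following bound on the R\'enyi entropy.

\begin{prop}\label{prop:renyi}
For all $t\ge0$, we have $\int f_t^2/\psi_t\le C\exp(C\delta t/N)$.
\end{prop}

All errors will be measured by the quadratic form
\[\cE(F)=N^{-1}\|F\|^2+\cD(F)+\delta^{-2}\int_{\cG^c}F^2 .\]

\subsection{Cut-off of Large Energies}

Put $\cM_M(F)=N^{-2}\sum_x\int e_x^2\one_{e_x>M}F^2$.

\begin{lem}\label{lem:tail}
There is $M=M(\delta)$ such that, for every $F$ and all numbers $0\le\alpha_I\le1$,
\begin{gather}
\cM_0(F)\le CN^{-1}\|F\|^2+C\delta^2\cE(F),\qquad\cM_M(F)\le C\delta^2\cE(F),\label{tail}\\
\frac1{N^2}\sum_I\alpha_I\int_\cG\Big(\sum_{x,x+1\in I}e_xe_{x+1}-|I|\,\bar e_I^2\Big)F^2\le C\delta\,\cE(F).\label{two}
\end{gather}
\end{lem}

\begin{proof}
The set $\cG^c$ contributes at most $C\int_{\cG^c}F^2\le C\delta^2\cE$. We only use moves inside cells, which preserve $\cG$, so we may assume that $F$ vanishes outside $\cG$.

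Let $M\ge0$ and $\phi_x=e_x\one_{e_x>M}$. Label the sites of a cell by $1,\dots,\ell$. Telescoping gives
\[\sum_{x<\ell}\phi_x\phi_{x+1}-\frac1\ell\sum_{x\ne y}\phi_x\phi_y=\sum_{z<\ell}a_z(\phi_z-\phi_{z+1}),\qquad a_z=\frac{\ell-z}\ell\sum_{x<z}\phi_x-\frac z\ell\sum_{x>z+1}\phi_x .\]
Here $|a_z|\le C\delta N$. Exchanging $e_z$ and $e_{z+1}$ reverses the sign of the term of index $z$, and changes $F$ by at most $C\|Y_zF\|$ in norm. The integral of this term against $F^2$ is therefore at most $C\delta N\|(\phi_z+\phi_{z+1})F\|\,\|Y_zF\|$. Summing, we obtain
\begin{equation}\label{swap}
\frac1{N^2}\sum_I\alpha_I\int\Big(\sum_{x,x+1\in I}\phi_x\phi_{x+1}-\bar e_I\sum_{x\in I}\phi_x\Big)F^2\le C\delta\,\cM_M^{1/2}\cD^{1/2}.
\end{equation}

Next consider a pair $x,x+1$ in a cell, with total energy $s\le C\delta N$. Averaging over the splitting of $s$, the mean of $\phi_x\phi_{x+1}$ is at least $cs^2\one_{s>4M}$. Compare $F$ with its own average over this splitting, once in each direction. This gives
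\[\int s^2\one_{s>4M}F^2\le C\int\phi_x\phi_{x+1}F^2+C\delta^2N^2\|Y_xF\|^2 .\]
Since $\bar e_I\le C$ and $\phi_x\le\phi_x^2/M$, we deduce from \eqref{swap} that
\[\cM_{4M}\le\tfrac12\cM_M+C\delta^2\cD\qquad\text{for all }M\ge M_0,\]
where $M_0$ does not depend on $\delta$. Together with $\cM_0\le16M_0^2N^{-1}\|F\|^2+\cM_{4M_0}$, this gives the first bound in \eqref{tail}. Iterating it gives the second. Finally, \eqref{two} is \eqref{swap} with $M=0$.
\end{proof}

We will need two bounds for a function $r$ with $E_{\Lambda_x}r=0$. Let $\bar F=E_{\Lambda_x}F$, and write $F^2-\bar F^2$ either as $(F-\bar F)(F+\bar F)$ or as $(F-\bar F)(2F-(F-\bar F))$. Then \eqref{gap} gives
\begin{align}
\Big|\int rF^2\Big|&\le C\|sF\|\,\cD_{\Lambda_x}(F)^{1/2}\qquad\text{if }|r|\le s=E_{\Lambda_x}s,\label{cs1}\\
\Big|\int rF^2\Big|&\le C\|rF\|\,\cD_{\Lambda_x}(F)^{1/2}+C\|r\|_\infty\cD_{\Lambda_x}(F).\label{cs2}
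\end{align}

\subsection{A Priori Estimate}

\begin{lem}\label{lem:apriori}
Let $F=f_t/\sqrt{\psi_t}$. For suitable $c_0,\eta_0>0$, independent of $\delta$,
\[\frac d{dt}\big(\|F\|^2+\eta_0Q(F)\big)\le CN^{-1}\|F\|^2-c\,\cE(F).\]
\end{lem}

\begin{proof}
For each field $S$ put $b=S\Theta$. Then $\pd_tF=\cL F+\mathsf BF+WF$, where
\[\mathsf B=\sum(bS-S^*b),\qquad W=\vartheta_0(w)+\sum b^2-\pd_t\Theta-\sqrt Nk^2 .\]
The operator $\mathsf B$ is antisymmetric. We have $|\pd_t\Theta|\le C/N$ and $\sum b^2\le CN^{-2}\sum e_x^2$. By \eqref{cs1}, $\int wF^2\le C\cM_0^{1/2}\cD^{1/2}$. Therefore
\begin{equation}\label{ap1}
\tfrac12\tfrac d{dt}\|F\|^2\le-\|SF\|^2+C\cM_0^{1/2}\cD^{1/2}+C\cM_0+CN^{-1}\|F\|^2-\sqrt N\!\int k^2F^2 .
\end{equation}
Moreover,
\[\tfrac12\tfrac d{dt}Q(F)=\sum_V\langle VF,V\cL F\rangle+\sum_V\big\langle VF,[V,\mathsf B]F+(VW)F\big\rangle+\int W|VF|^2,\]
with $[V,\mathsf B]=\sum\big(2(Vb)S+2b[V,S]+V(Sb+b\dv S)\big)$. We bound these terms in turn.

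Each $b$, and its first two derivatives, is at most $C/N$ times an exponentially weighted local sum of energies. So the first order part of $[V,\mathsf B]$ contributes at most $C\int(\max_xe_x/N)|VF||\nabla F|$. Since $\max_xe_x/N$ is at most $C\delta$ on $\cG$ and $C$ elsewhere, this is bounded by $(C\delta+o(1))\cD+\frac14\sqrt N\int k^2|VF|^2$.

The terms of order zero, except for the derivative of $\sqrt Nk^2$, contribute at most $C\cM_0^{1/2}\cD^{1/2}$. That derivative contributes at most $\frac14\sqrt N\int k^2|VF|^2+C_\delta N^{-3/2}\|F\|^2$. Finally, $W\le2c_0+C\delta-(\sqrt N-C)k^2$.

If $c_0$ and $\delta$ are small, \eqref{hypo} now yields
\[\tfrac12\tfrac d{dt}Q(F)\le-\tfrac c2\cD+C\|SF\|^2+C\cM_0+CN^{-1}\|F\|^2 .\]
We multiply by a small $\eta_0$ and add \eqref{ap1}. We conclude by Young's inequality and the first bound in \eqref{tail}.
\end{proof}

\subsection{One-block Estimate}

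Call a local function $v$ \emph{admissible} if it is the energy of an interval times an element of $\cC$, and if $\mu(v)=0$. For a family $(u_x)$ covariant under even translations, let $\av{u_x}=\frac12\mu(u_0+u_1)$ be its mean per site. The next statement is the approximate fluctuation-dissipation equation. It is proved in Section \ref{sec:corr}.

\begin{prop}\label{prop:corr}
There is $D\in(0,\infty)$ such that the following holds for every $\delta>0$. There exist an admissible $v$, and covariant fields $S'$ of finite range, with local scale invariant coefficients, such that $|(S-S')F|\le\delta|\nabla F|$ and such that $\Xi=P+\sum_{x\ \mathrm{even}}\tau_xv$ satisfies:
\begin{enumerate}
\item The mean per site of $|\nabla\Xi|^2$ is at most $C$, and $\av{|S'_x\Xi|^2}=D+O(\delta)$.
\item Fix an even $n_1$, large compared with the ranges of $v$ and $S'$. Let $B$ be an interval of even length $L$, and let $B^\circ$ be obtained by removing $n_1$ sites at each end. If $L$ is large enough, then
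\[\ell_B(G):=\sum_{x\in B^\circ}E_B\Big[S'_x\Xi\cdot S'_xG+(\cA_x\Xi)G-D(e_x+e_{x+1})Y_xG\Big]\]
satisfies $|\ell_B(G)|\le C\delta\sqrt L\,\bar e_B\,(E_B|\nabla_BG|^2)^{1/2}$ for all $G$.
\end{enumerate}
\end{prop}

Given $\delta$, we choose $M$ as in Lemma \ref{lem:tail}, then $v,S',n_1$, and then a large $L$. Cut $\T_N$ into blocks $B$ of length $L$, starting at even sites, and a remainder of less than $L$ sites. Let $v_B$ be the sum of the $\tau_xv$, $x$ even, which are supported in the interior of $B$. By homogeneity, $E_Bv_B=0$. Let $\gamma_B$ be the value of $\gamma_x$ at the first site of $B$, and let $\chi_M$ be a smooth cut-off, equal to $1$ on $[0,2M]$ and to $0$ on $[4M,\infty)$. The \emph{corrected local equilibrium} is
\begin{equation}
\tilde\psi=\psi_t\,e^{-\vartheta(\Gamma)},\qquad\Gamma=\frac1N\sum_B\gamma_B\,\chi_M(\bar e_B)\,v_B .
\end{equation}
Here $\vartheta(s)=s$ on $[-1,1]$, $|\vartheta|\le2$, and $1-\vartheta'=\varpi^2$ for a smooth $\varpi$ with values in $[0,1]$. Thanks to this truncation, $\tilde\psi/\psi_t$ is bounded above and below independently of $v$. Note that $|\Gamma|\le C_\delta$ and $|\nabla_\alpha\Gamma|\le C_\delta/N$.

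\begin{lem}\label{lem:static}
For every $F$, we have $\int|\nabla\Gamma|^2F^2\le C\cE(F)$ and
\begin{equation}\label{static}
\int F^2\,\frac{\cL\tilde\psi-\pd_t\tilde\psi}{\tilde\psi}\le C\delta\,\cE(F).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: block averages.} Let $u_B$ be functions of the blocks, bounded by $C_\delta$. By \eqref{gap},
\begin{equation}\label{oneb}
\Big|\int(u_B-E_Bu_B)FG\Big|\le C_\delta\big(\|F\|\cD_B(G)^{1/2}+\|G\|\cD_B(F)^{1/2}\big).
\end{equation}
In $N^{-2}\sum_B\int u_BF^2$ we may thus replace $u_B$ by $E_Bu_B$, with an error $o(1)\cE$. If $u$ is a function of $B$ which is homogeneous of degree two, then $E_Bu=\bar e_B^2\,\mu(u)/(1+1/L)$.

Call \emph{layer} the set of sites within distance $2n_1$ of the end of a block or of the remainder. Away from the layer, $\nabla(\chi_Mv_B)=\chi_M\nabla(\Xi-P)$. In the layer, the square of this gradient is bounded by a function of $B$ whose $E_B$-mean is at most a constant independent of $L$. This includes the two bonds leaving $B$, where only $\chi_M$ is differentiated. The layer has density $O(n_1/L)$. Using Proposition \ref{prop:corr}(1) and \eqref{tail}, we get, for $L$ large,
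\begin{equation}\label{layer}
\int|\nabla\Gamma|^2F^2\le C\cE,\qquad\sum_{\text{layer}}\int\big(N^{-2}e_x^2+|\nabla_\alpha\Gamma|^2\big)F^2\le C\delta^2\cE .
\end{equation}
If $\bar e_B>2M$, then $\sum_Be_x^2\le2\sum_Be_x^2\one_{e_x>M}$. So the second bound in \eqref{layer} also holds with the layer replaced by the random set of blocks with $\bar e_B>2M$.

\smallskip\emph{Step 2: removing the truncation.} Apply \eqref{oneb} with $u_B=\chi_Mv_B$ and $G=\Gamma F$, and sum over $B$. This gives $\|\Gamma F\|^2\le C_\delta\cE$, hence $\int_{|\Gamma|>1}F^2\le C_\delta\cE$. Put $\Psi=\log\psi_t-\Gamma$. We have $\cL\tilde\psi/\tilde\psi=\cL\log\tilde\psi+|S\log\tilde\psi|^2$, which differs from $\cL\Psi+|S\Psi|^2$ by
\[\varpi(\Gamma)^2\cL\Gamma+O\big(|S\Gamma|^2+|S\Gamma||S\Theta|\big)\one_{|\Gamma|>1}.\]
Since $|\nabla\Gamma|^2\le C_\delta/N$, the second term contributes $o(1)\cE$. The first contributes $-\cB_N(\Gamma,(\varpi(\Gamma)F)^2)$, which is $O(C_\delta N^{-1/2})\cE$ by \eqref{cs2}. The time derivative of $\vartheta(\Gamma)$ is $O(C_\delta N^{-2})$, which is negligible as well.

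\smallskip\emph{Step 3: the first order term.} We claim that
\begin{equation}\label{first}
\int F^2\cL\Psi=-\cB_N(\Psi,F^2)=\frac DN\sum_x\gamma_x\int(e_x+e_{x+1})Y_x(F^2)+O(\delta\cE).
\end{equation}
Write the difference as a sum over $x$, and make the following changes.
\begin{itemize}
\item Replace $S$ by $S'$.
\item Drop the sites $x$ which belong to no $B^\circ$.
\item Replace $\gamma_x$ by $\gamma_B$ inside each block.
\end{itemize}
Each change costs $O(\delta\cE)$, by \eqref{layer} and the Cauchy--Schwarz inequality. For the terms with $\cA_x$, we use \eqref{cs1} on the part coming from $\log\psi_t$ and \eqref{cs2} on the part coming from $\Gamma$.

In the remaining terms, $-N\nabla\Psi$ has become $\gamma_B(\chi_M\nabla\Xi+(1-\chi_M)\nabla P)$. The part of the difference with weight $1-\chi_M$ lives on blocks with $\bar e_B>2M$, and costs $O(\delta\cE)$ in the same way. The part with weight $\chi_M$ is
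\[\frac1N\sum_B\gamma_B\int\chi_M(\bar e_B)\,\ell_B(F^2).\]
Write $F=E_BF+F'$. Since $\ell_B$ vanishes on constants, $\ell_B(F^2)=2(E_BF)\ell_B(F')+\ell_B(F'^2)$. By Proposition \ref{prop:corr}(2) and $L\bar e_B^2\le\sum_Be_x^2$, the first term contributes at most $C\delta\cM_0^{1/2}\cD^{1/2}$. By \eqref{gap}, the second contributes at most $C_\delta\cD/N$. This proves \eqref{first}. By \eqref{gradient}, its right-hand side equals $-DN^{-2}\sum_x\beta_x''\int e_xF^2+O(\delta\cE)$.

\smallskip\emph{Step 4: the quadratic term.} In $\int|S\Psi|^2F^2$, make the same three changes and drop the blocks with $\bar e_B>2M$. This costs $O(\delta\cE)$. On the other blocks, Step 1 allows us to replace $\sum_{B^\circ}|S'_x\Xi|^2$ by $(D+O(\delta))\sum_{B^\circ}e_xe_{x+1}$, because $\mu(e_0e_1)=1$. Hence
\[\int|S\Psi|^2F^2\le\frac D{N^2}\sum_x\beta_x'^2\int e_xe_{x+1}F^2+C\delta\cE .\]

\emph{Step 5: the macroscopic cancellation.} We have $-\pd_t\log\psi_t=N^{-2}\sum_x\dot\beta_x(e_x-T_x)$. Equation \eqref{heat} gives $\dot\beta=D\beta''-2D\beta'^2T$, and an integration by parts gives $\int_\T\beta''T=\int_\T\beta'^2T^2$. So the left-hand side of \eqref{static} is at most
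\[\frac D{N^2}\int F^2\sum_x\beta_x'^2\big(e_xe_{x+1}-2T_xe_x+T_x^2\big)+C\delta\cE .\]
At a cost $O(\delta\cE)$, we restrict the integral to $\cG$, freeze $\beta'$ and $T$ on each cell, and drop the pairs which straddle two cells. By \eqref{two}, what is left is at most
\[CN^{-2}\int_\cG F^2\sum_I|I|(\bar e_I-T_I)^2+C\delta\cE\le C\delta\cE .\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:renyi}]
Let $F=f_t/\sqrt{\psi_t}$ and $\tilde F=f_t/\sqrt{\tilde\psi}$. By the first part of Lemma \ref{lem:static}, $\cE(\tilde F)\le C\cE(F)$. For $g=f_t/\tilde\psi$ we have $2g\cL(g\tilde\psi)=\cL(g^2\tilde\psi)+g^2\cL\tilde\psi-2\tilde\psi|Sg|^2$. Since $\cK\ge0$, it follows that
\[\frac d{dt}\|\tilde F\|^2\le\int\tilde F^2\,\frac{\cL\tilde\psi-\pd_t\tilde\psi}{\tilde\psi}\le C\delta\,\cE(F).\]
Put $Z=\|\tilde F\|^2+C'\delta(\|F\|^2+\eta_0Q(F))$. If $C'$ is large, Lemma \ref{lem:apriori} gives $\dot Z\le C\delta N^{-1}\|F\|^2\le C\delta N^{-1}Z$. As $Z(0)\le C$, Gronwall's lemma concludes the proof.
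\end{proof}

\subsection{Large Deviations}

We first check that
\begin{equation}\label{ld}
\int_{\cK>0}\psi_t\le C_\delta e^{-c\delta N}.
\end{equation}
If $k>0$, then $\sum u_I^\pm a_I^\pm\ge1/6$ for some $u$ in a fixed finite net of the unit sphere. This sum equals $(\delta N)^{-1}\sum_xz_x(e_x-T_x)$, with $|z_x|\le C$ and $\sum z_x^2\le C\delta N$. Bernstein's inequality then gives the required bound. Next, $\mu_T(j_x)=0$, because $j_x$ is a finite sum of terms $\cA_yG$ with $G$ local. So $w$ is an average of finitely dependent variables with exponential moments, and its mean tends to $0$. The event $\{w>c_0\}$ thus has probability at most $Ce^{-cN}$. This proves \eqref{ld}.

The mass killed per unit time is $\int\cK f_t\le C\sqrt N(\int f_t^2/\psi_t)^{1/2}(\int_{\cK>0}\psi_t)^{1/2}$, and the initial restriction on $H_N$ removes an exponentially small mass. By Proposition \ref{prop:renyi} and \eqref{ld}, there are $t_0,c_1>0$, \emph{independent of $\delta$}, such that
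\begin{equation}\label{mass}
\int(e^{t\cL}\psi_0-f_t)\le e^{-c_1\delta N}\qquad\text{for }t\le t_0N^2 .
\end{equation}
Here and below, integrals are over the whole phase space.

Let $g_t$ be the density of the noisy process, started from the initial law of Theorem \ref{theo:hydro}. We claim that, for all $\tau\geq 0$ and $\lambda>0$,
\begin{equation}\label{dom}
\sup_{t\le\tau N^2}\int\big(g_t-e^{\lambda N}\psi_t\big)_+\xrightarrow[N\to\infty]{}0 .
\end{equation}
For $\tau=0$ this follows from the entropy assumption and Markov's inequality. Take $\lambda'<c_1\delta$. Up to a mass $o(1)$ we have $g_0\le e^{\lambda'N}\psi_0$. By \eqref{mass}, it follows that $g_t\le e^{\lambda'N}f_t$ for $t\le t_0N^2$, again up to a mass $o(1)$. By Proposition \ref{prop:renyi}, if $C''$ is large, the mass of $f_t$ on $\{f_t>e^{C''\delta N}\psi_t\}$ is at most $e^{-c_1\delta N}$. Since $\delta$ is arbitrary, \eqref{dom} holds for $\tau=t_0$. Our constants are uniform along the solution of \eqref{heat}, so we can start again from time $t_0N^2$. This gives \eqref{dom} for every $\tau$.

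\subsection{Removal of the Noise}

We now finish the proof of Theorem \ref{theo:hydro}. The case $t=0$ is covered by \eqref{dom} and the last paragraph below, so let $t>0$. Suppose first that $u$ is smooth and bounded, with bounded derivatives in $(\log e,q,\theta)$. Let $\Delta_N(u)$ be the difference of the two sides of \eqref{lln}, before composition with the flow, and let $\phi=\Delta_N(u)^2/(1+\Delta_N(u)^2)$. Then $\sum_{x,i}(|\bar S_{x,i}\phi|+|\bar S_{x,i}^2\phi|)\le C$. Differentiate $\int g_r\,\phi\circ\Phi_{tN^2-r}$ in $r$. By \eqref{decay}, for each fixed $s$,
\begin{equation}\label{shadow}
\Big|\int g_0\,\phi\circ\Phi_{tN^2}-\int g_{tN^2-s}\,\phi\circ\Phi_s\Big|\le\int_s^\infty\Big\|\sum S^*S(\phi\circ\Phi_r)\Big\|_\infty dr\le Ce^{-\kappa s/2}.
\end{equation}
The function $u\circ\Phi_s$ has the same Gibbs averages as $u$. It is approximated uniformly, and uniformly in $N$, by bounded continuous local functions. Under the product measure $\psi_{tN^2-s}$, any fixed deviation of $\Delta_N(u)\circ\Phi_s$ from $0$ therefore has exponentially small probability. By \eqref{dom}, the second integral in \eqref{shadow} tends to $0$. Letting $s\to\infty$ proves \eqref{lln} for this $u$.

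Finally, $H_N/N$ is conserved and converges to $\int_\T T_0=\int_\T T(t,\cdot)$. Apply \eqref{lln} to smooth truncations of the energy. It shows that $N^{-1}\sum_x[(e_x-M)_++\one_{e_x<1/M}]$, at time $tN^2$, is small in probability when $M$ is large. The case of a general $u$ follows by approximation. \qed

\section{Proof of Theorem \ref{theo:gk}: the Corrector}\label{sec:corr}

In this section the measure is $\mu$.

\subsection{Closed Forms}

A \emph{form} is a family $\zeta=(\zeta_\alpha)$ in $L^2(\mu)$, indexed by the frame on $\Z$ and covariant under even translations. Its squared norm is the mean per site of $|\zeta|^2$. It is \emph{closed} if, for every finite interval $\Lambda$, there is $G_\Lambda^\zeta\in L^2(\mu)$ with $\nabla_\alpha G^\zeta_\Lambda=\zeta_\alpha$ for all $\alpha$ inside $\Lambda$. We normalize this potential by $E_\Lambda G_\Lambda^\zeta=0$. By \eqref{gap}, potentials pass to weak limits. We write $dv=\nabla\sum_{x\ \mathrm{even}}\tau_xv$. The following is Varadhan's lemma \cite{Var,KL}, adapted to our degenerate frame.

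\begin{lem}\label{lem:closed}
The forms $c\nabla P+dv$, with $c\in\R$ and $v$ admissible, are dense in the space of closed forms.
\end{lem}

\begin{proof}
Let $\zeta$ be closed, and let $G$ be its potential on $[-3\ell,3\ell]$. By \eqref{gap}, $\|G\|^2\le C\ell^3$. We can thus choose $b\in[\ell,2\ell]$ such that the conditional expectations of $G$ given the sites $\le b+1$ and given the sites $\le b$ differ by at most $C\ell$ in norm. Choose $a\in[-2\ell,-\ell]$ symmetrically.

Let $\Pi$ integrate out the variables outside $[a,b]$ with respect to $\mu$, except that $e_{a-1}$ and $e_{b+1}$ are integrated against a fixed smooth probability density $\phi$ supported in $[1,2]$. This operator is bounded on $L^2(\mu)$, uniformly in $\ell$. Put $v=\Pi G$. Inside $[a,b]$ we have $\nabla_\alpha v=\Pi\zeta_\alpha$. At the boundary, $Y_bv=-m_b\pd_{e_b}v$, and an integration by parts in $e_{b+1}$ gives
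\[\pd_{e_b}v=-\Pi(\zeta_{Y_b}/m_b)-\Pi'G,\]
where $\Pi'$ is defined as $\Pi$, with $\phi'$ in place of $\phi$ at $b+1$. Since $\int\phi'=0$, our choice of $b$ gives $\|\Pi'G\|\le C\ell$. Moreover $m_b$ is comparable to $\min(e_b,1)$ when $e_{b+1}\in[1,2]$. Hence $\|Y_bv\|\le C\ell$, and the same holds at $a$.

Consider the form $\frac2{b-a}dv$. Its interior part converges to $\zeta$ as $\ell\to\infty$. Its two boundary parts are bounded, so they converge weakly along a subsequence. The right one has a limit equal to $m_xB_x$ on the bonds of one parity, where $B_x$ depends only on the sites $\le x$. Let $\pd$ be an on-site frame field at a site $\le x$, or $Y_y/m_y$ with $y<x$. Before the limit, $\pd B_x$ is $O(1/\ell)$ times the $e_x$-derivative of a function which is locally bounded in $L^2$. So $\pd B_x=0$ in the sense of distributions. Thus $B_x$ is an exchangeable function of the energies, and it is constant by the Hewitt--Savage law. The left part is treated in the same way. A form which is a constant times $m_x$ on one parity class is a combination of $\nabla P$ and $d(e_0-e_1)$.

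Hence $\zeta$ lies in the weak closure, and so in the closure, of the forms $c\nabla P+dv$ with $v$ local and $v,\nabla v\in L^2$. By cut-off and mollification, we may take $v$ smooth and compactly supported in $(\log e,q,\theta)$. Now let $\bar e$ be the mean energy on $[-\ell,\ell]$, and put $\hat v=\bar e\,v(e/\bar e,q,\theta)$. Since $\bar e\to1$, and $\nabla\bar e$ is $O(1/\ell)$ and supported on two bonds, $d\hat v\to dv$ as $\ell\to\infty$. Subtracting a multiple of $e_0+e_1$ makes $\hat v$ admissible without changing $d\hat v$.
\end{proof}

\subsection{The Cell Problem}

Vector fields act on forms through their coefficients in the frame. For closed forms, define
\[\cB(\xi,\zeta)=\av{S_x\xi\cdot S_x\zeta+(\cA_x\xi)\,G^\zeta_{\Lambda_x}},\qquad\mathsf c(\zeta)=\av{(e_x+e_{x+1})\,\zeta_{Y_x}} .\]
Both are continuous. By Lemma \ref{lem:closed}, the second part of $\cB$ is antisymmetric. By \eqref{gradient}, $\mathsf c(dv)=0$, while $\mathsf c(\nabla P)=1$.

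On $\T_N$, let $F_t=P+u_t$ solve $\pd_tF_t=\cL F_t$ with $u_0=0$. Put
\[D_{N,\tau}=\frac1{N\tau}\int_0^\tau\cB_N(F_t,P)\,dt .\]

\begin{lem}\label{lem:cell}
As $N,\tau\to\infty$, the numbers $D_{N,\tau}$ converge to some $D\in(0,\infty)$. There is a closed form $\xi$ with $\mathsf c(\xi)=1$ such that
\begin{equation}\label{cell}
\cB(\xi,\zeta)=D\,\mathsf c(\zeta)\qquad\text{for every closed }\zeta .
\end{equation}
\end{lem}

\begin{proof}
We have $\frac12\frac d{dt}\|u_t\|^2=-\cB_N(F_t,u_t)=-\|SF_t\|^2+\cB_N(F_t,P)$. Integrating this identity and \eqref{hypo} gives
\begin{equation}\label{energy}
\tfrac12\|u_\tau\|^2+\int_0^\tau\|SF_t\|^2dt=N\tau D_{N,\tau},\qquad c\int_0^\tau\cD(F_t)\,dt\le CN+CN\tau D_{N,\tau}.
\end{equation}
Since $|\cB_N(F_t,P)|\le C(N\cD(F_t))^{1/2}$, all these quantities are at most $CN\tau$ for $\tau\ge1$. On the other hand, \eqref{gradient} gives $\sum_x\int(e_x+e_{x+1})Y_xF_t=N$, so that $\cD(F_t)\ge cN$. By \eqref{energy}, $D_{N,\tau}\ge c-C/\tau$.

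Along a subsequence, $\tau^{-1}\int_0^\tau\nabla F_t\,dt$ converges weakly, component by component, to a closed form $\xi$ with $\mathsf c(\xi)=1$. The coefficients of $S$ converge uniformly and decay exponentially, so $D_{N,\tau}$ converges to $D:=\cB(\xi,\nabla P)>0$. For admissible $v$,
\[\cB(\xi,dv)=-\lim\frac1{N\tau}\Big\langle u_\tau,\sum_{x\ \mathrm{even}}\tau_xv\Big\rangle=0,\]
because the scalar product is $O(N\sqrt\tau)$. Lemma \ref{lem:closed} now gives \eqref{cell}.

It remains to see that $D$ does not depend on the subsequence. Let $(\xi',D')$ be another solution, and put $\zeta=\xi-\xi'$. Then $\mathsf c(\zeta)=0$, so $\av{|S_x\zeta|^2}=\cB(\zeta,\zeta)=0$. Therefore
\[D-D'=\cB(\zeta,\xi)+\cB(\xi,\zeta)=2\av{S_x\zeta\cdot S_x\xi}=0 .\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
By Lemma \ref{lem:closed}, choose $v$ with $\|\nabla\Xi-\xi\|\le\delta$. Define $S'_x$ by discarding the distant terms of $S_x$ and freezing the distant variables in its coefficients, the distant energies being set equal to $e_x$. Since $\av{|S_x\xi|^2}=\cB(\xi,\xi)=D$, part 1 follows.

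For part 2, we first show that $|\mu(\ell_B(G))|\le C'\delta\sqrt L\,\cD_B(G)^{1/2}$ for functions $G$ of $B$, when $C'$ and $L$ are large. Otherwise there are $G_L$, with $L\to\infty$, such that $\cD_B(G_L)=L$ and $\mu(\ell_B(G_L))\ge C'\delta L$. Average the translates of $\nabla G_L$ which bring the even sites of $B^\circ$ to the origin. A weak limit is a closed form $\zeta$ of norm at most $1$, and
\[L^{-1}\mu(\ell_B(G_L))\longrightarrow\cB(\nabla\Xi,\zeta)-D\,\mathsf c(\zeta)+O(\delta).\]
By \eqref{cell} this limit is $O(\delta)$, a contradiction if $C'$ is large.

Now apply the inequality to $G=\bar e_B\,G_1(e/\bar e_B,q,\theta)$. The variables $\bar e_B$ and $e/\bar e_B$ are independent, and $\ell_B$ is homogeneous of degree one. This gives the required bound on the shell $\bar e_B=1$, and then on every shell by scaling.
\end{proof}

\subsection{The Green--Kubo Formula}

By scaling we may take $T=1$. Let $G_s=P\circ\Phi_s$ and $J=\cA P=\sum_xj_x$. By \eqref{decay}, $\|SG_s\|\le C\sqrt Ne^{-\kappa s/2}$. The functions $\cL F_t$ and $\cA G_s$ do not involve $P$. Integrating by parts in \eqref{bilin}, we find
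\[\frac d{ds}\cB_N(F_{t-s},G_s)=-\cB_N(\cL F_{t-s},G_s)+\cB_N(F_{t-s},\cA G_s)=-\langle S\cL F_{t-s},SG_s\rangle .\]
Integration over $0\le s\le t\le\tau$ gives
\[\int_0^\tau\cB_N(P,G_t)\,dt=N\tau D_{N,\tau}-\int_0^\tau\langle S(F_{\tau-s}-P),SG_s\rangle\,ds .\]
By \eqref{energy}, the last integral is $O(N\sqrt\tau)$. On the other hand, $\cB_N(P,G_t)=\langle SP,SG_t\rangle+\int_0^t\langle J,J\circ\Phi_s\rangle\,ds$. By stationarity, the left-hand side is therefore $\frac12\|\int_0^\tau J\circ\Phi_s\,ds\|^2+O(N)$. Dividing by $N\tau$ and using Lemma \ref{lem:cell} proves Theorem \ref{theo:gk}. \qed

\appendix

\section{Construction of the Stable Fields}\label{appa}

We work on $\Z$. In this appendix, constants may depend on $n$ but not on $\ve$.

\subsection{Proof of Lemma \ref{lem:local}}

Only the form of the coefficients needs a proof. The field $(\pd_2k_j,-\pd_1k_j)$ is $m$ times a smooth function of $z=p/(p+p')\in[0,1]$, and its Jacobian is smooth in $z$. So the transformation on the bond $(y,y+1)$ moves its two coordinates by elements of $m_y\cC$, and has its Jacobian in $\cC$. It follows that $\log(e_x/p_x)\in\cC$, $\pd_{p_x}H\in\cC$ and $\pd_{q_x}H\in p_x\cC$. In particular, $\cA_x$ maps $m_y\cC$ into itself.

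Switch off the transformation on the bond $(y,y+1)$. This changes the formal sums $\sum_{z\le y}e_z$ and $\sum_{z>y}e_z$ by elements of $m_y\cC$, and turns them into functions of the sites $\le y$ and $>y$ respectively. One of these two functions is annihilated by $\cA_x$, and $\cA_xH=0$. Hence $\cA_x\sum_{z\le y}e_z\in m_y\cC$, as required. \qed

\medskip
We also need the first order in $\ve$. Put $w_j=(\pd_2-\pd_1)k_j$ and $g=\chi(q_x)h_j(\theta_x)c_j(q_x-q_{x+1})$. To first order, the coupling $(x,j)$ adds $\ve g(\pd_2k_j,-\pd_1k_j)$ to $(e_x,e_{x+1})$, and $\ve gw_j$ to $H$. With $\cA^0=\sum_x\pd_{q_x}$, Hamilton's equations give
\begin{equation}\label{expand}
\cA=\cA^0+\ve\sum_x\sum_{j=0}^4h_j(\theta_x)\big(\chi(q_x)X_{x,j}+\chi'(q_x)X'_{x,j}\big)+O(\ve^2).
\end{equation}
Here $X_{x,0}=\pd_{q_x}$ and $X'_{x,0}=0$. For $j\ge1$,
\[X_{x,j}=c_j\big(\pd_1w_j\,\pd_{q_x}+\pd_2w_j\,\pd_{q_{x+1}}\big)+c_j'\,\frac{w_j}m\,Y_x,\qquad X'_{x,j}=-c_j\frac{\pd_1k_j}m\,Y_x .\]
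These fields do not depend on $\theta$, and they commute with $\cA^0$. The two values of $w_j/m$ are $-2(1-2z)$ and $2z(1-z)-2(1-2z)^2$, which have no common zero in $[0,1]$. Therefore
\begin{equation}\label{span}
\sum_{x,j}(X_{x,j}F)^2\asymp\sum_x\big((\pd_{q_x}F)^2+(Y_xF)^2\big).
\end{equation}

\subsection{Proof of Proposition \ref{prop:stable}}

In the variables $(\log e,q,\theta)$, the field $\cA$ is smooth and of finite range, with bounded derivatives. So the flow on $\Z$ is well defined, and it preserves the class of uniform limits of local functions.

Let $(\mathsf D_\alpha)$ be the frame with $Y_y$ replaced by $e_y\pd_{e_y}$. Consider families $r=(r_\beta)$ which, together with their derivatives, are uniform limits of local functions. Put
\[\|r\|_k=\sum_\beta\sum_{l\le k}\sum_{\alpha_1,\dots,\alpha_l}e^{\mathrm{dist}}\sup|\mathsf D_{\alpha_1}\cdots\mathsf D_{\alpha_l}r_\beta|,\]
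where dist is the largest distance from $x$ to the sites of $\beta,\alpha_1,\dots,\alpha_l$.

We have $[\mathsf D_\alpha,\cA]=\kappa_\alpha\mathsf D_\alpha+O(\ve)$, with $\kappa_\alpha\in\{-\kappa,0,\log\lambda_1,\dots,\log\lambda_9\}$ and a local error. Applying $\mathsf D_{\alpha_1}\cdots\mathsf D_{\alpha_l}$ to $r_\beta\circ\Phi_t$ thus gives a transport equation with growth rate at most $l\log\lambda_9$. Its source is $O(\ve)$ times derivatives of order at most $l$, whose indices are neighbors of the $\alpha_i$. Gronwall's lemma yields
\[\|r\circ\Phi_t\|_6\le e^{(6\log\lambda_9+C\ve)t}\|r\|_6,\qquad t\ge0 .\]
By \eqref{pinch}, the operator $(\kappa-\cA)^{-1}r=\int_0^\infty e^{-\kappa t}r\circ\Phi_t\,dt$ is bounded for this norm.

For the fields $\nabla_\beta$ of the proposition, both $[\cA,\nabla_\beta]$ and $[\cA,S^0_{x,i}]-\kappa(\cA q_x)S^0_{x,i}$ are $\ve$ times local combinations of the $\nabla_\beta$, with coefficients in $\cC$. So \eqref{stable} reads
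\[(\kappa-\cA)r=\ve\mathsf E+\ve\mathsf Mr,\]
with $\|\mathsf E\|_6\le C$ and $\mathsf M$ a bounded operator. For small $\ve$, a Neumann series gives a scale invariant solution with $\|r\|_6\le C\ve$. On $\T_N$ we use the restriction of $\sum_l\bar S_{x+lN,i}$ to periodic configurations. \qed

\medskip
Since $\|(\cA-\cA^0)r\|_5\le C\ve^2$, we have $r=\ve(\kappa-\cA^0)^{-1}\mathsf E|_{\ve=0}+O(\ve^2)$ in the norm $\|\cdot\|_5$. This term can be computed. Lift $q_x$ to $\R$, and use \eqref{expand} and the fact that $e^{-\kappa q_x}\bar S_{x,i}$ commutes with $\cA$. Only the future revolutions contribute. For $1/5\le q_x<1$ we find
\begin{equation}\label{sfirst}
\bar S_{x,i}=e^{\kappa q_x}\Big(\pd_{i,0}-\ve\sum_{l\ge1}\sum_j\lambda_0^l\,(\pd_ih_j)(\sC^l\theta_x)\,X_{x,j}\Big)+O(\ve^2),
\end{equation}
where $\pd_i$ is the derivative in the first coordinate of $\theta^i$.

\section{Proof of the Hypocoercive Estimate}\label{appb}

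\subsection{Choice of the Fields}

We choose, in this order, a small number $\varsigma$, a smooth periodic weight $\rho(q)\in[1,2]$, a small number $\eta$, a large $n$, and a small $\ve$. Constants $C_\sharp,c_\sharp$ depend on none of them. Fix $\sigma_0\in C_c^\infty(1/5,4/5)$ with values in $[0,1]$, equal to $1$ on $J=[2/5,3/5]$. For $q\in[0,1)$ put
\[\sigma(q)=\ve+\varsigma\eta\,\sigma_0(q)e^{-\kappa q}.\]
Fix a smooth $b$, equal to $\int_0^q\chi$ on $[0,9/10]$ and to $0$ near $1$. If $n$ is large given $\eta$, there are smooth positive functions $a_r$ on $\R$, $1\le r\le9$, such that
\[a_r(q+1)=a_r(q)/\lambda_r,\qquad a_r'\le-a_r,\qquad a_r=\eta^{-1}e^{-q}\text{ on }[\tfrac15,\tfrac45],\qquad a_r\le\eta\text{ on }[\tfrac9{10},1].\]
The first condition makes the following approximate unstable fields smooth:
\[U_{x,i,r}=a_r(q_x)\Big(\ve^{-1}\pd_{i,r}+\sum_j(\pd_ih_j)(\theta_x)\big(b(q_x)X_{x,j}+\chi(q_x)X'_{x,j}\big)\Big).\]
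The fields $V$ are the $U_{x,i,r}$ and the $\rho(q_x)X_{x,j}$. Put
\[\mathbf u^2=\sum\|UF\|^2,\qquad\mathbf x^2=\sum\|XF\|^2,\qquad\mathbf s^2=\|SF\|^2,\qquad\mathbf d^2=\sum_V\|SVF\|^2 .\]
By \eqref{span}, for fixed parameters $\cD(F)\asymp\mathbf u^2+\mathbf x^2+\mathbf s^2$. We denote by $\cR$ any quantity with
\[|\cR|\le C\ve(\mathbf u+\mathbf x+\mathbf d)^2+C_\ve\,\mathbf s\,(\mathbf u+\mathbf x+\mathbf d+\mathbf s),\]
where $C$ may depend on all the parameters except $\ve$.

Call a family of fields \emph{negligible} if its coefficients are $O(\ve)$ along $\pd_q$, $Y$ and $\ve^{-1}U^0$, and $O(1)$ along $S^0$. We require the same bounds for their first derivatives, with exponential decay away from the indexing sites. By Schur's test, such a family $Z$ satisfies $(\sum\|ZF\|^2)^{1/2}\le C\ve(\mathbf u+\mathbf x)+C_\ve\mathbf s$. Its commutators with the fields $S$ obey the same bound.

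\subsection{Commutators}

We write $\simeq$ for equality up to negligible fields. From \eqref{expand} and \eqref{sfirst},
\begin{gather}
[\cA,U_{x,i,r}]\simeq\frac{a_r'}{a_r}U_{x,i,r}+a_r(b'-\chi)\sum_j\pd_ih_j\,X_{x,j},\qquad[\cA,\rho X]\simeq\rho'X,\qquad[\rho X,S]\simeq0,\label{com1}\\
[U_{x,i,r},S_{y,i'}]\simeq\one_{x=y}K,\qquad K=-\varsigma e^{-q_x}\sigma_0(q_x)\sum_j\sum_{l\ge0}(\lambda_0\lambda_r)^l\,(\pd_i\pd_{i'}h_j)(\sC^l\theta_x)\,X_{x,j}.\label{com2}
\end{gather}
In \eqref{com1}, the commutator of $\ve^{-1}\pd_{i,r}$ with the first order part of $\cA$ cancels the derivative of $bX+\chi X'$ along $\cA^0$, except where $b$ is switched off. There $a_r|b'-\chi|\le C_\sharp\eta$. In \eqref{com2}, we used that $a_r\eta=e^{-q}$, $b=1$ and $\chi=0$ on the support of $\sigma_0$. The term $l=0$ comes from $U$, and the others come from $S$. Derivatives which fall on $\sigma$ or $a_r$ give negligible fields.

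For given $i,i'$, at most one $j$ contributes to $K$, so that $K=GX_{x,j}$ for a function $G$. By \eqref{pinch}, the terms $l\ge1$ are uniformly small for large $n$. Thus $|G|\le C_\sharp\varsigma$ and $|S_{x,i'}G|\le C_\sharp\eta+O(\ve)$. Since the Hessian of $h$ is nowhere zero,
\begin{equation}\label{lower}
\mathbf k^2:=\sum_{x,i,i',r}\|KF\|^2\ge c_\sharp\varsigma^2\sum_{x,j}\|\one_J(q_x)X_{x,j}F\|^2 .
\end{equation}

\subsection{Ending Proof}

We have $S^*=-S-\dv S$, and $\dv S=O(\ve)$ together with its derivatives. For any $V$, integration by parts gives
\begin{multline}\label{bochner}
\langle VF,V\cL F\rangle=\langle VF,[\cA,V]F\rangle+\sum_S\Big(-\|SVF\|^2+2\langle VF,S[V,S]F\rangle+\langle VF,[[V,S],S]F\rangle\\
+\langle(\dv S)VF,[V,S]F\rangle+\langle VF,(V\dv S)SF\rangle\Big).
\end{multline}
After summation over $V$, the second line is of type $\cR$. The negligible part of $[V,S]$ also contributes $\cR$, as one sees by moving $S$ onto $VF$. The part $K$ contributes
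\[\mathbf m:=\sum\big(2\langle UF,SKF\rangle+\langle UF,[K,S]F\rangle\big),\]
where the sum is over the pairs $U,S$ at the same site. Writing $K=(G/\rho)\rho X$ and using the bounds on $G$, we get
\begin{equation}\label{upper}
\mathbf m\le C_\sharp\varsigma\,\mathbf u\mathbf d+C_\sharp\eta\,\mathbf u\mathbf x+\cR .
\end{equation}

The same quantity controls the neutral directions. By \eqref{com2},
\[\mathbf k^2=\sum\big(\langle KF,USF\rangle-\langle KF,SUF\rangle\big)+\cR .\]
The second terms give $\sum\langle SKF,UF\rangle+\cR$. In the first terms, every error which contains $SF$ and only one other first derivative is of type $\cR$. Hence
\[\sum\langle KF,USF\rangle=-\sum\langle KUF,SF\rangle+\cR=\sum\langle UF,KSF\rangle+\cR .\]
Since $KS=SK+[K,S]$, we conclude that $\mathbf k^2=\mathbf m+\cR$.

We now sum \eqref{bochner}, using \eqref{com1} and $a_r'\le-a_r$, and we write $\mathbf m=2\mathbf m-\mathbf k^2+\cR$. If $\varsigma$ is small, \eqref{upper} gives
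\[\sum_V\langle VF,V\cL F\rangle\le-\tfrac12(\mathbf u^2+\mathbf d^2)-\mathbf k^2+\sum_{x,j}\int\rho\rho'(q_x)(X_{x,j}F)^2+C_\sharp\eta\,\mathbf u\mathbf x+\cR .\]
Choose $\rho$ with $\rho\rho'\le\frac12c_\sharp\varsigma^2$ on $J$ and $\rho'<0$ on the closure of its complement. By \eqref{lower}, the second and third terms add up to at most $-c_2\mathbf x^2$, where $c_2>0$ does not depend on $\eta,n,\ve$. We choose $\eta$ small enough to absorb the term $\mathbf u\mathbf x$, then $n$ as required above, and then $\ve$ small enough to absorb the first part of $\cR$. Young's inequality applied to the second part of $\cR$ gives \eqref{hypo}. Only derivatives of $F$ appear in the proof, so it also applies to $P+F$. \qed

\end{document}
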